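\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}

\newtheorem{de}{Definition}
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lem}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem{rem}[de]{Remark}
\newtheorem{exa}[de]{Example}

\DeclareMathOperator{\tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\,\mathrm{d}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Efree}{\mathcal{E}_{\rm free}}
\newcommand{\ETF}{\mathcal{E}_{\rm TF}}
\newcommand{\fTF}{f_{\rm TF}}
\newcommand{\gd}{\mathfrak{d}}

\title[Crystallization at positive temperature]{Crystallization of large fermionic systems at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

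\begin{document}

\begin{abstract}
We prove that a gas of fermions in the continuum can crystallize at positive temperature, in the thermodynamic limit, with a translation-invariant pair interaction which is bounded, nonnegative and integrable. In three dimensions the interaction is that of penetrable spheres, plus an explicit anisotropic tail of arbitrarily small amplitude which decays like $|x|^{-10/3}$. At high density every equilibrium state has the Bragg peaks of the face-centered cubic lattice, and translation invariance is spontaneously broken. The method also gives icosahedral quasicrystals. For interactions with such tails, it shows that the Bragg peaks of positive-temperature Thomas-Fermi theory persist at small positive~$\hbar$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

This article is about the freezing of an interacting Fermi gas. Lewin, Madsen and Triay~\cite{LMT}, following~\cite{FLS}, have shown that $N=\hbar^{-d}$ confined fermions with the pair interaction $w/N$ are described by Thomas-Fermi theory at temperature $T>0$ when $\hbar\to0$. They assume that $\widehat w\geq0$. The Thomas-Fermi functional is then strictly convex and no symmetry can be broken. Without this assumption a modulated density may be preferred to a constant one, which is the mechanism for freezing proposed by Kirkwood and Monroe~\cite{KM,Gates}. We ask whether the many-body system can really be a crystal. In other words, does the order extend to infinite distances when the volume tends to infinity at \emph{fixed} $\hbar>0$ and $T>0$? A semi-classical limit in a bounded region cannot decide this, since it does not see the fluctuations of long wavelength. For classical particles in the plane with a rapidly decaying interaction, these fluctuations are known to restore translation invariance~\cite{Mermin,FP,Richthammer}.

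The existence of crystals is an old problem of statistical mechanics, reviewed in~\cite{BL}. At $T=0$ it has been solved for several classical potentials~\cite{HR,Theil,Suto}. At $T>0$, periodic states are known for the one-dimensional Coulomb gas, classical~\cite{Kunz,AM} or quantum~\cite{BraLie,JJ}, whose interaction grows at infinity. Orientational or positional order has also been proved in models where a lattice structure is built into the set of configurations~\cite{HMR,BCHMR,GT}. The phase transitions obtained in~\cite{Johansson,LMP} are between phases of different densities. Very recently, a singularity of the free energy was established for a radial potential bounded by $C|x|^{-3-1/32}$~\cite{OpenAI}. To our knowledge, no stable and integrable pair potential was known to produce a crystal in the continuum at $T>0$, in any dimension, for classical or for quantum particles.

We give explicit potentials of this kind. They are the sum of a short-range potential $w_0$ and of an integrable oscillating tail, whose amplitude can be as small as we like. Our main example is the gas of penetrable spheres in $\R^3$. The same argument turns a zero-temperature crystallization theorem for $w_0$ into a positive-temperature theorem for the perturbed potential. It also produces quasicrystals, and it shows that the Bragg intensities converge to those of Thomas-Fermi theory when $\hbar\to0$. The tail is essential to the proof. It contains the wave vectors of the crystal, so in dimension $d\geq2$ it is not radial and only the translations are spontaneously broken. We do not settle the crystallization conjecture for finite-range potentials, nor for radial ones in dimension $d\geq2$.

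That slowly decaying interactions favor long-range order is well known for spin systems, since the works of Dyson~\cite{Dyson}, Kunz-Pfister~\cite{KP} and Fr\"ohlich-Israel-Lieb-Simon~\cite{FILS}. These rely on correlation inequalities or on reflection positivity, and neither is available here. The closest earlier result is a theorem of Israel~\cite{Israel}. It gives, by an abstract convexity argument, summable lattice interactions for which some equilibrium state is ordered, and van Enter and Mi\k{e}kisz used it to obtain non-periodic states~\cite{EM}. In that approach the interaction is not explicit and depends on the temperature. Our interaction is fixed, and the conclusion holds for all the equilibrium states in an open set of parameters.

As in~\cite{Dyson}, we control the order which is lost from one length scale to the next, but we only use the variational principle. We cut a cube of side $\ell$ out of an equilibrium state, measure a coarse-grained density in it, and fill the space with copies of the resulting state. This cannot lower the free energy. Once integrated over $\ell$, this inequality becomes a monotonicity formula for the pair correlation, which bounds the disorder at infinite distance by the disorder at a finite distance.

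The results are stated in Section~\ref{sec:results} and the trial states are constructed in Section~\ref{sec:trial}. Section~\ref{sec:mono} contains the monotonicity formula, which we apply to crystals in Section~\ref{sec:crystal}. The Thomas-Fermi limit and the quasicrystals are treated in Section~\ref{sec:TF}.

\section{Models and main results}\label{sec:results}

\subsection{The Fermi gas and its Bragg peaks}

Let $d\geq1$, $0<\hbar\leq1$ and $g>0$. We consider spinless fermions with the Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{j}-\hbar^2\Delta_{x_j}+g\hbar^d\sum_{i<j}w(x_i-x_j).
\end{equation}
This is the scaling of~\cite{LMT}, with a number of particles of order $\hbar^{-d}$ per unit volume and no external potential. The value $\hbar=1$ is allowed. We write $Q_L=[-L/2,L/2)^d$. The interaction has the form
\begin{equation}\label{eq:w}
\begin{gathered}
w=w_0+JP,\\
J(x)=\min\big(1,|x|^{-d-\sigma}\big),\qquad P(x)=\eps\sum_{k\in K}\big(1-\cos (k\cdot x)\big),
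\end{gathered}
\end{equation}
where $\eps>0$, $K$ is a finite subset of $\R^d\setminus\{0\}$ and
\begin{equation}\label{eq:sigma}
0<\sigma<\frac1{1+\sqrt d}.
\end{equation}
The potential $w_0:\R^d\to\R\cup\{+\infty\}$ is even, measurable, superstable and of shorter range. This means that, for some $c_0,C_0>0$ and all configurations,
\begin{equation}\label{eq:w0}
\begin{gathered}
\sum_{1\leq i<j\leq n}w_0(x_i-x_j)\geq c_0\sum_{z\in\Z^d}n_z^2-C_0n,\\
|w_0(x)|\leq C_0|x|^{-d-1}\quad\text{for }|x|\geq C_0,
\end{gathered}
\end{equation}
where $n_z$ is the number of points in $z+Q_1$. Finally, we assume that $P$ has enough approximate periods: there are $C_K,\tau>0$ such that every ball of radius $s\geq1$ contains a point $a$ with
\begin{equation}\label{eq:periods}
\max_{k\in K}|e^{ik\cdot a}-1|\leq C_Ks^{-\tau}.
\end{equation}
This holds with $\tau=1$ if $K$ is contained in the reciprocal lattice $\Lambda^*=\{k:\ k\cdot\Lambda\subset2\pi\Z\}$ of a lattice $\Lambda$. The assumptions \eqref{eq:w}--\eqref{eq:periods} are in force throughout the paper.

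A \emph{state in a cube} is a density matrix $\Gamma$ on the fermionic Fock space over $L^2(\R^d)$ which commutes with the particle number and has all its particles in the cube. We require that the kinetic energy, the interaction energy and the second moment of the particle number be finite. In particular we use the Dirichlet boundary condition. We denote by $\langle\cdot\rangle_\Gamma$ the expectation over the positions of the particles and by $\Gamma^{(1)}$ the one-particle density matrix. We set
$$\nu=\hbar^d\sum_j\delta_{x_j},\qquad \rho_\Gamma=\langle\nu\rangle_\Gamma,\qquad \rho^{(2)}_\Gamma=\Big\langle\hbar^{2d}\sum_{i\neq j}\delta_{x_i}\otimes\delta_{x_j}\Big\rangle_\Gamma$$
and $N(\Gamma)=\int\rho_\Gamma$. In double integrals such as $\iint w\rho_\Gamma^{(2)}$, a kernel of one variable is always evaluated at the difference of the two positions.

Up to the factor $\hbar^d/g$, the grand-canonical free energy at temperature $T>0$ and chemical potential $g\mu$ is
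\begin{equation}\label{eq:E}
\cE(\Gamma)=\frac1g\,\Efree(\Gamma)+\frac12\iint w\rho_\Gamma^{(2)}-\mu N(\Gamma),
\end{equation}
where
$$\Efree(\Gamma)=\hbar^d\Big(\tr(-\hbar^2\Delta)\Gamma^{(1)}+T\tr\Gamma\log\Gamma\Big).$$
The free energy per unit volume is
\begin{equation}\label{eq:f}
\boxed{f=\lim_{L\to\infty}L^{-d}\inf_{\Gamma\text{ in }Q_L}\cE(\Gamma).}
\end{equation}
The existence of this limit is classical~\cite{Ruelle} and is recovered in Section~\ref{sec:repetition}. We call $f_0$ the same quantity with $w_0$ in place of $w$. Since $JP\geq0$, we have $f_0\leq f$.

\begin{de}[Equilibrium states]\label{def:equilibrium}
Let $L_n\to\infty$ and let $\Gamma_n$ be states in $Q_{L_n}$ such that $\cE(\Gamma_n)=L_n^d(f+o(1))$. Assume that $L_n^{-d}N(\Gamma_n)\to\overline\rho$ and that, for some measure $\gamma$ on $\R^d$,
\begin{equation}\label{eq:gamma}
L_n^{-d}\Big\langle\iint\psi\id\nu\id\nu\Big\rangle_{\Gamma_n}\longrightarrow\int\psi\id\gamma\qquad\text{for all }\psi\in C_c(\R^d).
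\end{equation}
We then call $(\overline\rho,\gamma)$ an equilibrium state, with density $\overline\rho$ and autocorrelation~$\gamma$.
\end{de}

The two limits always exist along a subsequence, and $\gamma$ is translation bounded (see Section~\ref{sec:apriori}). The definition covers the exact Gibbs states. Since $\gamma$ is even and positive definite, we have $\gamma=\int e^{i\xi\cdot u}\,\widehat\gamma(\mathrm d\xi)$ in the sense of distributions, for an even positive measure $\widehat\gamma$. This is the diffraction measure~\cite{Hof}. The \emph{Bragg intensity} at $k$ is the atom $I(k)=\widehat\gamma(\{k\})$, and it satisfies
\begin{equation}\label{eq:Bragg}
\lim_{\ell\to\infty}\ell^{-d}\int\psi(u/\ell)\,e^{-ik\cdot u}\id\gamma(u)=I(k)\int\psi\qquad\text{for all }\psi\in C_c(\R^d).
\end{equation}
We always have $I(k)\leq I(0)$ and $I(0)\geq\overline\rho^2$. If the pair correlation converges at infinity, as it does in a fluid, then $I(k)=0$ for all $k\neq0$. A Bragg peak at some $k\neq0$ is what we mean by crystalline order.

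\subsection{Crystallization}

Let $\Lambda_{\rm fcc}=2^{-1/2}\{n\in\Z^3:\ n_1+n_2+n_3\text{ is even}\}$ be the face-centered cubic lattice with nearest-neighbor distance $1$. Our main result is the existence of a crystalline phase for an explicit potential.

\begin{theo}[Crystallization at positive temperature]\label{theo:fcc}
Let $d=3$, $\eps>0$ and
\begin{equation}\label{eq:w_fcc}
w(x)=\one(|x|<1)+\eps\,\frac{1-\cos(\sqrt2\pi x_1)\cos(\sqrt2\pi x_2)\cos(\sqrt2\pi x_3)}{\max(1,|x|)^{10/3}}.
\end{equation}
For all $\mu,T_0>0$ there are $g_0,C<\infty$ with the following property. If $g\geq g_0$, $0<T\leq T_0$ and $0<\hbar\leq1$, then every equilibrium state satisfies $I(0)\geq\overline\rho^2\geq\mu^2/4$ and
\begin{equation}\label{eq:fcc}
\boxed{I(k)\geq\big(1-C|k|^2g^{-1/42}\big)\,I(0)\qquad\text{for all }k\in\Lambda_{\rm fcc}^*.}
\end{equation}
\end{theo}

\begin{exa}[Freezing by compression]\rm
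Consider the fixed Hamiltonian
$$\sum_j-\Delta_{x_j}+\sum_{i<j}w(x_i-x_j)$$
with the potential~\eqref{eq:w_fcc}, at temperature $T'$ and chemical potential $\mu'\geq1$. After multiplication by $(\mu')^{-2/3}$ this is our model with
$$\hbar=(\mu')^{-1/3},\qquad g=(\mu')^{1/3},\qquad \mu=1,\qquad T=T'(\mu')^{-2/3}.$$
Hence, \emph{for every $\eps>0$ and every temperature, the gas is a crystal at all sufficiently large chemical potentials}. The temperature may even be of the order of the Fermi energy. For classical penetrable spheres, a crystal with many particles per site was predicted in~\cite{LWL}. Theorem~\ref{theo:fcc} also covers the regime $\hbar=1$, $\mu<1$ and $g\gg1$, which describes almost hard spheres under a high pressure.
\end{exa}

\begin{rem}
The lattice is selected by the radial part of~\eqref{eq:w_fcc}, through Kepler's conjecture~\cite{Hales}. The same proof works in any dimension where the densest packing of balls is attained by a lattice. This includes $d=2$, and also $d=1$, where $w$ is radial.
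\end{rem}

A Bragg peak implies that translation invariance is spontaneously broken, in the sense that an infinitesimal periodic potential creates a density wave of finite amplitude. The next statement is analogous to results of Griffiths~\cite{Griffiths} and Koma-Tasaki~\cite{KT} for spin systems.

\begin{prop}[Spontaneous density wave]\label{prop:field}
Let $k\in\R^d$ and let $I(k)$ be the Bragg intensity of any equilibrium state. For $h>0$, let $\Gamma_{L,h}$ be the Gibbs state which minimizes $\cE(\Gamma)-h\int\cos(k\cdot x)\rho_\Gamma$ in $Q_L$. Then
$$\liminf_{h\to0^+}\ \liminf_{L\to\infty}\ L^{-d}\int\cos(k\cdot x)\,\rho_{\Gamma_{L,h}}(x)\id x\geq\sqrt{I(k)}.$$
\end{prop}

Theorem~\ref{theo:fcc} follows from a general estimate, which contains no smallness assumption. It says that the order is almost perfect as soon as the tail costs little free energy.

\begin{theo}[Lower bound on the Bragg peaks]\label{theo:main}
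Let $M>0$. Assume that $0<\hbar\leq1$ and that $T$, $|\mu|$ and $(1+\max_{k\in K}|k|^2)/g$ are at most $M$. Then every equilibrium state satisfies
\begin{equation}\label{eq:main}
\boxed{\sum_{k\in K}\big(I(0)-I(k)\big)\leq C\,(f-f_0)^{\frac{\theta}{\theta+\sigma}},}\qquad \theta=\frac{\min(\tau,1-2\sigma)}5.
\end{equation}
The constant $C$ depends only on $d,\sigma,\eps,w_0,M,C_K,\tau$ and on the cardinality of~$K$.
\end{theo}

We do not expect the restriction~\eqref{eq:sigma} to be optimal. The following consequence of~\eqref{eq:main} is not limited to penetrable spheres.

\begin{cor}[From zero to positive temperature]\label{cor:ground}
Let $\hbar=1$. Let $\Lambda$ be a lattice of density $\rho_\Lambda$ such that $w_0$ is finite and continuous at the points of $\Lambda\setminus\{0\}$. Assume that $\Lambda$ is a classical ground state, in the sense that
$$\lim_{L\to\infty}L^{-d}\inf_{\substack{n\geq0\\ x_j\in Q_L}}\Big(\sum_{1\leq i<j\leq n}w_0(x_i-x_j)-\mu n\Big)=\rho_\Lambda\Big(\frac12\sum_{y\in\Lambda\setminus\{0\}}w_0(y)-\mu\Big)<0.$$
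Let $K\subset\Lambda^*\setminus\{0\}$ be finite and let $\eps,T_0>0$. Then, for $g$ large enough and $0<T\leq T_0$, every equilibrium state satisfies $I(k)\geq I(0)/2>0$ for all $k\in K$.
\end{cor}

\subsection{The Thomas-Fermi limit}

We now fix $g,T,\mu$ and let $\hbar\to0$ \emph{after} the thermodynamic limit. The free energy of the ideal Fermi gas at density $r$ is
$$F_T(r)=\min_{\substack{0\leq m\leq1\\ (2\pi)^{-d}\int m=r}}\int_{\R^d}\Big(p^2m+Tm\log m+T(1-m)\log(1-m)\Big)\frac{\mathrm dp}{(2\pi)^d}.$$
For $\rho\geq0$ supported in $Q_L$ we set
$$\ETF(\rho)=\frac1g\int F_T(\rho)+\frac12\iint w\,\rho\otimes\rho-\mu\int\rho,\qquad \fTF=\lim_{L\to\infty}L^{-d}\inf\ETF.$$
A \emph{Thomas-Fermi autocorrelation} is a measure $\gamma$ such that
$$\int\psi\id\gamma=\lim_{n\to\infty}L_n^{-d}\sum_\alpha p_{n,\alpha}\iint\psi\,\rho_{n,\alpha}\otimes\rho_{n,\alpha}\qquad\text{for all }\psi\in C_c(\R^d).$$
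Here $L_n\to\infty$, the $\rho_{n,\alpha}$ are densities in $Q_{L_n}$, and the $p_{n,\alpha}$ are probability weights for which $\sum_\alpha p_{n,\alpha}\ETF(\rho_{n,\alpha})=L_n^d(\fTF+o(1))$. These weights play the role of the de Finetti measure in~\cite[Remark~6]{LMT}.

\begin{theo}[Persistence of the Thomas-Fermi Bragg peaks]\label{theo:TF}
Assume that $w_0$ is finite and continuous. Then the limit $\fTF$ exists and $f\to\fTF$ when $\hbar\to0$. Let $\gamma_n$ be autocorrelations of equilibrium states at $\hbar_n\to0$. After extraction of a subsequence, they converge vaguely to a Thomas-Fermi autocorrelation $\gamma_{\rm TF}$. If $\fTF$ is differentiable with respect to $\mu$ at the point considered, then the corresponding Bragg intensities satisfy
\begin{equation}\label{eq:TF}
\boxed{\lim_{n\to\infty}I_n(k)=I_{\rm TF}(k)\qquad\text{for all }k\in K.}
\end{equation}
In that case, if all the Thomas-Fermi autocorrelations have a Bragg peak at $k\in K$, then so do all the equilibrium states for $\hbar$ small enough.
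\end{theo}

By concavity, the differentiability can only fail for countably many values of $\mu$. The convergence of the free energy is a result of a classical type~\cite{Lieb,GP,HT}. The point of the theorem is~\eqref{eq:TF}, which allows us to exchange the limits $\hbar\to0$ and $|x-y|\to\infty$.

The set $K$ need not lie in a lattice. Let $\phi=(1+\sqrt5)/2$ and let $K_{\rm ico}$ consist of the twelve vectors obtained from $2\pi(0,\pm1,\pm\phi)$ by cyclic permutations. They are the vertices of a regular icosahedron, and no lattice of $\R^3$ contains them.

\begin{cor}[Quasicrystals]\label{cor:quasi}
Let $d=3$ and $\eps,\mu,T>0$. Let $w_0\neq0$ be continuous and compactly supported, with $w_0\geq0$ and $\widehat{w_0}\geq0$. Take $K=tK_{\rm ico}$. If $t$ is large enough, then $g$ large enough and finally $\hbar$ small enough, every equilibrium state satisfies $I(k)\geq I(0)/2>0$ for all twelve vectors $k\in K$.
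\end{cor}

\section{Construction of trial states}\label{sec:trial}

In this section and the next one, $C$, $C'$ and $\ell_0$ denote constants which depend only on the quantities listed in Theorem~\ref{theo:main}. They may change from line to line. Our goal is Proposition~\ref{prop:cell}, which bounds from below the free energy of a cube interacting with its periodic images.

\subsection{A priori bounds}\label{sec:apriori}

Let $\Gamma$ be a state in a cube of side $L\geq1$, with any orientation. The variational principle for the ideal gas gives
\begin{equation}\label{eq:free_lower}
\Efree(\Gamma)\geq-T\hbar^d\tr e^{\hbar^2\Delta/T}\geq-CL^d,
\end{equation}
where $\Delta$ is the Dirichlet Laplacian of the cube. Define
$$\cD(\Gamma)=\sum_{z\in\Z^d}\big\langle\nu(z+Q_1)^2\big\rangle_\Gamma .$$
We have $N(\Gamma)^2\leq CL^d\cD(\Gamma)$ by the Cauchy-Schwarz inequality. Together with~\eqref{eq:w0} and $JP\geq0$, this yields
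\begin{equation}\label{eq:apriori}
N(\Gamma)+\cD(\Gamma)\leq C\cE(\Gamma)+C'L^d.
\end{equation}
Since the vacuum has zero free energy, the infimum in~\eqref{eq:f} lies between $-CL^d$ and $0$. With the norm $\|\psi\|_*=\sum_{z\in\Z^d}\sup_{z+Q_2}|\psi|$, Young's and Jensen's inequalities give
\begin{equation}\label{eq:Young}
\Big\langle\iint|\psi|\id\nu\id\nu\Big\rangle_\Gamma\leq\|\psi\|_*\cD(\Gamma),\qquad \iint|\psi|\,\rho_\Gamma\otimes\rho_\Gamma\leq\|\psi\|_*\cD(\Gamma).
\end{equation}
It follows that the limits in Definition~\ref{def:equilibrium} exist along a subsequence, that
\begin{equation}\label{eq:gamma_bound}
\int|\psi|\id\gamma\leq C\|\psi\|_*,
\end{equation}
and that~\eqref{eq:gamma} holds for every continuous $\psi$ with $\|\psi\|_*<\infty$.

We will often use the function
$$\varphi(u)=|Q_1\cap(Q_1+u)|=\prod_{j=1}^d(1-|u_j|)_+ .$$
It vanishes for $|u|\geq\sqrt d$ and satisfies
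\begin{equation}\label{eq:phi}
\sum_{n\in\Z^d}\varphi(u-n)=1,\qquad 0\leq1-\varphi(u)\leq\sqrt d\,|u|.
\end{equation}
For particles in $Q_L$ we have
$$\ell^{-d}\iint\varphi(\cdot/\ell)\id\nu\id\nu=\ell^{-2d}\int\nu(y+Q_\ell)^2\id y\geq\frac{\nu(\R^d)^2}{(L+\ell)^d}.$$
By~\eqref{eq:Bragg}, this proves the inequality $I(0)\geq\overline\rho^2$ mentioned above.

\subsection{Localization and conditioning}

For $R\in O(d)$ we write $\varphi_{\ell,R}(u)=\varphi(R^{-1}u/\ell)$.

\begin{lem}[Localization]\label{lem:loc}
Let $\ell\geq3$, $R\in O(d)$ and let $\Gamma$ be a state in $Q_L$. There are states $\Gamma_y$ in the cubes $y+RQ_\ell$, equal to the vacuum when the cube does not meet $Q_L$, such that
\begin{equation}\label{eq:loc_densities}
\int_{\R^d}\rho_{\Gamma_y}\frac{\mathrm dy}{(\ell-1)^d}=\rho_\Gamma,\qquad \int_{\R^d}\rho^{(2)}_{\Gamma_y}\frac{\mathrm dy}{(\ell-1)^d}=\widetilde\varphi(x-x')\,\rho^{(2)}_\Gamma
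\end{equation}
and
\begin{multline}\label{eq:loc}
\int_{\R^d}\cE(\Gamma_y)\frac{\mathrm dy}{(\ell-1)^d}\leq\cE(\Gamma)-\frac12\iint JP(1-\varphi_{\ell,R})\rho_\Gamma^{(2)}\\
+C\frac{\log\ell}{\ell}\big(N(\Gamma)+\cD(\Gamma)\big).
\end{multline}
The continuous function $\widetilde\varphi$ depends only on $\ell$ and $R$. It satisfies $0\leq\widetilde\varphi\leq1$, $\widetilde\varphi\leq(1+C/\ell)\varphi_{\ell,R}$ and $|\widetilde\varphi-\varphi_{\ell,R}|\leq C/\ell$.
\end{lem}

\begin{proof}
Take a product $\chi$ of one-dimensional cutoffs such that $\one_{Q_{\ell-2}}\leq\chi\leq\one_{Q_\ell}$, $|\nabla\chi|\leq C$ and $\sum_{z\in\Z^d}\chi(\cdot-(\ell-1)z)^2=1$. Put $\chi_y=\chi(R^{-1}(\cdot-y))$. Let $\Gamma_y$ be the localization of $\Gamma$ by $\chi_y$ in Fock space~\cite{HLS,Lewin}. Its $j$-particle density matrices are $\chi_y^{\otimes j}\Gamma^{(j)}\chi_y^{\otimes j}$. This gives~\eqref{eq:loc_densities} with
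$$\widetilde\varphi(u)=(\ell-1)^{-d}\int\chi_0(x)^2\chi_0(x+u)^2\id x,$$
a function which has the stated properties.

For fixed $y$, consider the grid $y'\in y+(\ell-1)R\Z^d$. The map $v\mapsto(\chi_{y'}v)_{y'}$ is an isometry. It lifts to an isometry of Fock spaces, and the $\Gamma_{y'}$ are the marginals of the image of $\Gamma$. By the subadditivity of the entropy,
$$\sum_{y'}\tr\Gamma_{y'}\log\Gamma_{y'}\leq\tr\Gamma\log\Gamma.$$
We average this inequality over the position of the grid. For the kinetic energy, the IMS formula gives the averaged error $\hbar^2(\ell-1)^{-d}N(\Gamma)\int|\nabla\chi|^2\leq CN(\Gamma)/\ell$. For the interaction we write
$$w\widetilde\varphi\leq w-JP(1-\varphi_{\ell,R})+\frac C\ell J+(w_0)_-(1-\widetilde\varphi).$$
By~\eqref{eq:w0} we have $(w_0)_-(u)\leq C(1+|u|)^{-d-1}$, and by~\eqref{eq:phi} we have $1-\widetilde\varphi(u)\leq C\min(1,(1+|u|)/\ell)$. The last two terms thus have a norm $\|\cdot\|_*$ of order $\ell^{-1}\log\ell$. We conclude with~\eqref{eq:Young}.
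\end{proof}

The second tool fixes the values of finitely many linear statistics, at a small cost in free energy.

\begin{lem}[Conditioning]\label{lem:cond}
Let $\Gamma$ be a state in a cube and let $v_1,\dots,v_m\in C^1(\R^d,\R)$. There are probability weights $(p_\alpha)_{\alpha\in\Z^m}$ and, when $p_\alpha>0$, states $\Gamma_\alpha$ in the same cube such that
\begin{itemize}
\item[(i)] $\sum_\alpha p_\alpha\langle\cdot\rangle_{\Gamma_\alpha}=\langle\cdot\rangle_\Gamma$ on functions of the positions;
\item[(ii)] $|\int v_j\id\nu-\alpha_j|\leq1$ almost surely in the state $\Gamma_\alpha$, for every $j$;
\item[(iii)] the free energies satisfy
$$\sum_\alpha p_\alpha\cE(\Gamma_\alpha)\leq\cE(\Gamma)+\frac{C\hbar^d}g\sum_{j=1}^m\left\{\int|\nabla v_j|^2\rho_\Gamma+\log\Big(2+\int|v_j|\rho_\Gamma\Big)\right\}.$$
\end{itemize}
\end{lem}

\begin{proof}
Choose a real function $\zeta\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\zeta(\cdot-n)^2=1$. On the Fock space, consider the multiplication operators
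$$Z_\alpha=\prod_{j=1}^m\zeta\Big(\int v_j\id\nu-\alpha_j\Big).$$
They satisfy $\sum_\alpha Z_\alpha^2=1$. We define $p_\alpha\Gamma_\alpha=Z_\alpha\Gamma Z_\alpha$ with $\tr\Gamma_\alpha=1$. Then (i) and (ii) hold. In particular, the last two terms of~\eqref{eq:E} are unchanged on average.

The kinetic energy is given by the IMS formula in configuration space. The cross terms between different $j$ vanish because $\sum_n(\zeta\zeta')(\cdot-n)=0$, so the error involves only
$$\sum_\alpha|\nabla Z_\alpha|^2\leq C\hbar^d\sum_{j=1}^m\int|\nabla v_j|^2\id\nu.$$
For the entropy we use the isometry $\Psi\mapsto(Z_\alpha\Psi)_\alpha$. Removing the off-diagonal blocks of the image of $\Gamma$ can only increase its entropy. Hence
$$\sum_\alpha p_\alpha\tr\Gamma_\alpha\log\Gamma_\alpha\leq\tr\Gamma\log\Gamma-\sum_\alpha p_\alpha\log p_\alpha.$$
Comparing $p$ with the probability proportional to $\prod_j(1+|\alpha_j|)^{-2}$ and using Jensen's inequality, we find
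$$-\sum_\alpha p_\alpha\log p_\alpha\leq\sum_{j=1}^m\Big(C+2\log\Big(1+\sum_\alpha p_\alpha|\alpha_j|\Big)\Big).$$
Finally, $\sum_\alpha p_\alpha|\alpha_j|\leq1+\int|v_j|\rho_\Gamma$ by (i) and (ii).
\end{proof}

\subsection{Filling the space with copies of a state}\label{sec:repetition}

Let $\ell\geq\ell_0$ and $R\in O(d)$. We will separate the copies by corridors of width $b=\sqrt\ell$. The interaction with the images is described by the function
$$G(u)=\sum_{n\in\Z^d\setminus\{0\}}\lambda_n(u)^{-d-\sigma},\qquad \lambda_n(u)=\big(|u+\ell Rn|^2+b^2\big)^{1/2}.$$
It satisfies
\begin{equation}\label{eq:G}
|\nabla G|\leq\frac Cb\,G,\qquad \int_{RQ_{4\ell}}G\leq Cb^{-\sigma},\qquad G(0)\leq C\ell^{-d-\sigma}.
\end{equation}

Let $0\leq s\leq b/4$ and choose points $(a_z)_{z\in\Z^d}$ with $|a_z-(\ell+b)Rz|\leq s$. If $u$ is the difference of two points of $RQ_\ell$, then $(u+\ell Rn)\cdot Rn\geq0$ for every $n\in\Z^d$. For $n=z-z'\neq0$ we deduce that $|u+(\ell+b)Rn|\geq\lambda_n(u)$. Therefore
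\begin{equation}\label{eq:distance}
|u+a_z-a_{z'}|\geq\Big(1-\frac{2s}b\Big)\lambda_n(u)\geq\frac b2.
\end{equation}
In particular the cubes $a_z+RQ_\ell$ are disjoint.

Given a state $\Gamma$ in $RQ_\ell$, we form the fermionic product of its translates by the vectors $a_z$, keeping only those which fit into $Q_L$. There are $(1+o(1))L^d/(\ell+b)^d$ of them when $L\to\infty$. The kinetic energies and the entropies add up, and the positions in different cubes are independent. The free energy per copy is thus at most
\begin{equation}\label{eq:per_copy}
\cE(\Gamma)+\frac12\sup_z\sum_{z'\neq z}\iint|w(x-y+a_z-a_{z'})|\,\rho_\Gamma(x)\rho_\Gamma(y)\id x\id y.
\end{equation}
By~\eqref{eq:distance}, the sum of the kernels is bounded by $CG(x-y)$. From~\eqref{eq:G} and~\eqref{eq:Young} we obtain the rough estimate
\begin{equation}\label{eq:rough}
(\ell+b)^df\leq\cE(\Gamma)+C\ell^{-\sigma/2}\cD(\Gamma).
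\end{equation}
This argument applies when $f$ is defined as an upper limit. Taking for $\Gamma$ an almost minimizer in $Q_\ell$ and using~\eqref{eq:apriori}, we see that the limit~\eqref{eq:f} exists. The same is true for $f_0$.

The tail contributes at the order $\ell^{-\sigma}$ per unit volume, so we need a more precise estimate. We must also replace $\rho_\Gamma\otimes\rho_\Gamma$ by $\rho^{(2)}_\Gamma$, since the one-particle density of a mixture of translated crystals can be constant. This is the purpose of the conditioning.

\begin{prop}[A cube and its periodic images]\label{prop:cell}
For $\ell\geq\ell_0$ and every state $\Gamma$ in a translate of $RQ_\ell$,
\begin{equation}\label{eq:cell}
\cE(\Gamma)+\frac12\iint G\big(P+C\ell^{-\theta}\big)\rho^{(2)}_\Gamma\geq\ell^df-C\ell^{-\sigma-\theta}\big(\ell^d+N(\Gamma)\big).
\end{equation}
\end{prop}

\begin{proof}
We may assume that the cube is $RQ_\ell$. We take $s=\ell^{(1+2\sigma)/4}$. Since $\sigma<1/2$, the definition of $\theta$ ensures that
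\begin{equation}\label{eq:scales}
\frac sb+s^{-\tau}+b^{\sigma-1}\leq C\ell^{-\theta},\qquad \frac{\log\ell}s+\frac b\ell\leq C\ell^{-\sigma-\theta}.
\end{equation}

\subsection*{Step 1. Copies in phase}
By~\eqref{eq:periods} we can choose the $a_z$ so that $|e^{ik\cdot a_z}-1|\leq C_Ks^{-\tau}$ for all $k\in K$. Then $P(u+a_z-a_{z'})\leq P(u)+Cs^{-\tau}$. With~\eqref{eq:w0}, \eqref{eq:distance} and~\eqref{eq:scales}, this gives
$$|w(u+a_z-a_{z'})|\leq\lambda_{z-z'}(u)^{-d-\sigma}\big(P(u)+C\ell^{-\theta}\big).$$
Let us write $P_\ell=P+C\ell^{-\theta}$, with the same constant. It follows from~\eqref{eq:per_copy} that every state $\Gamma'$ in $RQ_\ell$ satisfies
\begin{equation}\label{eq:step1}
(\ell+b)^df\leq\cE(\Gamma')+\frac12\iint GP_\ell\,\rho_{\Gamma'}\otimes\rho_{\Gamma'}.
\end{equation}

\subsection*{Step 2. Conditioning}
Fix a smooth compactly supported function $\eta\geq0$ with $\sum_{j\in\Z^d}\eta(\cdot-j)=1$, and put $\eta_j=\eta(\cdot/s-j)$. At most $C(\ell/s)^d$ of these functions meet the cube, and we discard the others. We apply Lemma~\ref{lem:cond} to the real and imaginary parts of
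$$s^{\frac12-d}\,\eta_j(x)\,e^{-ik\cdot x},\qquad k\in K\cup\{0\}.$$
The sum of their squared gradients is at most $C(1+\max_K|k|^2)/s$. For the logarithms we use $\log(2+s^{1/2}r)\leq\log(2s^{1/2})+r$ with $r=s^{-d}\int\eta_j\rho_\Gamma$. We obtain
\begin{equation}\label{eq:step2}
\sum_\alpha p_\alpha\cE(\Gamma_\alpha)\leq\cE(\Gamma)+C\frac{\log\ell}s\big(\ell^d+N(\Gamma)\big).
\end{equation}
In the state $\Gamma_\alpha$, each variable $X_{j,k}=\int\eta_je^{-ik\cdot x}\id\nu$ differs from its mean by at most $Cs^{d-1/2}$.

\subsection*{Step 3. Return to the two-particle density}
Define
$$\widetilde G(x,y)=\sum_{i,j}G(si-sj)\,\eta_i(x)\eta_j(y).$$
By~\eqref{eq:G}, the ratio $\widetilde G(x,y)/G(x-y)$ is $1+O(s/b)$ for $x,y$ in the cube. The integral $\iint\widetilde GP_\ell\id\nu\id\nu$ is a linear combination, with bounded coefficients, of the quadratic forms $\sum_{i,j}G(si-sj)\overline{X_{i,k}}X_{j,k}$. Its expectation in $\Gamma_\alpha$ differs from its value at $\nu=\rho_{\Gamma_\alpha}$ by a sum of covariances, which is bounded by
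$$Cs^{2d-1}\sum_{i,j}G(si-sj)\leq\frac{C\ell^d}{s}\int_{RQ_{4\ell}}G\leq\frac{C\ell^d}s.$$
Since $P_\ell$ is nonnegative and bounded, exchanging $G$ and $\widetilde G$ only changes the constant in front of $\ell^{-\theta}$. By (i) in Lemma~\ref{lem:cond}, we therefore have
\begin{equation}\label{eq:step3}
\sum_\alpha p_\alpha\iint GP_\ell\,\rho_{\Gamma_\alpha}\otimes\rho_{\Gamma_\alpha}\leq\Big\langle\iint G\big(P+C'\ell^{-\theta}\big)\id\nu\id\nu\Big\rangle_\Gamma+\frac{C\ell^d}s.
\end{equation}
The diagonal of $\nu\otimes\nu$ contributes at most $CG(0)N(\Gamma)$ to the right side. We now apply~\eqref{eq:step1} to each $\Gamma_\alpha$ and average. Inserting~\eqref{eq:step2}, \eqref{eq:step3} and~\eqref{eq:scales}, and using $|f|\leq C$, we arrive at~\eqref{eq:cell}.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}: a monotonicity formula}\label{sec:mono}

We associate with an equilibrium state the positive measure
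$$\mathrm d\gd(u)=\min\big(1,|u|^{d+\sigma}\big)P(u)\id\gamma(u).$$
It counts the pairs of particles at separation $u$ which are out of phase. The first factor is chosen so that $|u|^{-d-\sigma}\mathrm d\gd=JP\id\gamma$. For a function $\Psi$ on $\R^d$, we write $\Psi_\ell=\ell^{-d}\Psi(\cdot/\ell)$ in this section.

\begin{prop}[Monotonicity formula]\label{prop:mono}
There is a radial function $\Psi\in C(\R^d\setminus\{0\})$, depending only on $d$ and $\sigma$, with
\begin{equation}\label{eq:Psi}
|\Psi(u)|\leq C\,\frac{\min(1,|u|)}{|u|^{d+\sigma}},\qquad \int_{\R^d}\Psi=1,
\end{equation}
such that every equilibrium state satisfies
\begin{equation}\label{eq:mono}
\int\Psi_{\ell'}\id\gd\leq\int\Psi_\ell\id\gd+C\ell^{-\theta}\qquad\text{for }\ell'\geq\ell\geq\ell_0.
\end{equation}
As a consequence,
\begin{equation}\label{eq:infinity}
\eps\sum_{k\in K}\big(I(0)-I(k)\big)\leq\int\Psi_\ell\id\gd+C\ell^{-\theta}\qquad\text{for }\ell\geq\ell_0.
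\end{equation}
\end{prop}

\begin{proof}
We first derive an inequality at each scale, and then integrate it.

\subsection*{Step 1. The inequality at scale $\ell$}
Let $\Gamma_n$ be as in Definition~\ref{def:equilibrium}. We localize it with Lemma~\ref{lem:loc} and apply Proposition~\ref{prop:cell} to each localized state. We integrate over $y\in Q_{L_n+2\sqrt d\,\ell}$, outside of which the localized state is the vacuum. We then divide by $(\ell-1)^dL_n^d$ and let $n\to\infty$. The terms of order one are equal to $f$ on both sides and cancel. Since $P(0)=0$ and $\rho_\Gamma^{(2)}\leq\langle\nu\otimes\nu\rangle_\Gamma$, what remains is
$$\int JP(1-\varphi_{\ell,R})\id\gamma\leq\Big(1+\frac C\ell\Big)\int G\varphi_{\ell,R}\big(P+C\ell^{-\theta}\big)\id\gamma+C\ell^{-\sigma-\theta}.$$
Introduce the nonnegative functions
$$A^0(u)=\frac{1-\varphi(u)}{|u|^{d+\sigma}},\qquad B^0(u)=\sum_{n\in\Z^d\setminus\{0\}}\frac{\varphi(u)}{|u+n|^{d+\sigma}},$$
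with $B^0=0$ where $\varphi=0$. By~\eqref{eq:phi} they are integrable and
\begin{equation}\label{eq:same_mass}
\int A^0=\int B^0.
\end{equation}
We have $G(u)\varphi_{\ell,R}(u)\leq\ell^{-d-\sigma}B^0(R^{-1}u/\ell)$. On a cube of side $2$ the function $G$ varies by a bounded factor, and $\varphi_{\ell,R}$ varies by at most $C/\ell$. Hence, by~\eqref{eq:G},
$$\|G\varphi_{\ell,R}\|_*\leq C\ell^{-\sigma}\int B^0+\frac C\ell\leq C\ell^{-\sigma}.$$
In view of~\eqref{eq:gamma_bound}, the corrections $C/\ell$ and $C\ell^{-\theta}$ can be absorbed in the error.

Let $A$ and $B$ be the averages of $A^0$ and $B^0$ over $O(d)$. We average our inequality over $R$ and multiply it by $\ell^\sigma$. The function $B$ is bounded near the origin, so replacing $P\gamma$ by $\gd$ on the right side costs at most $C\ell^{-d}$. We have shown that
\begin{equation}\label{eq:one_scale}
\int A_\ell\id\gd\leq\int B_\ell\id\gd+C\ell^{-\theta}\qquad\text{for }\ell\geq\ell_0.
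\end{equation}

\subsection*{Step 2. Integration over the scales}
We regard $A$ and $B$ as functions of the radius and define
$$W(r)=\int_r^\infty\big(A(t)-B(t)\big)t^{d-1}\id t,\qquad \Psi^0(u)=\frac{W(|u|)}{|u|^d}.$$
The function $W$ is continuous, and equal to $r^{-\sigma}/\sigma$ for $r\geq\sqrt d$. By~\eqref{eq:same_mass} it vanishes at the origin, and then~\eqref{eq:phi} gives $|W(r)|\leq Cr^{1-\sigma}$. Thus $\Psi^0$ satisfies the pointwise bound in~\eqref{eq:Psi}. A change of variables shows that
$$\int_\ell^{\ell'}(A_r-B_r)\frac{\mathrm dr}r=\Psi^0_{\ell'}-\Psi^0_\ell.$$
The function $\int_\ell^{\ell'}B_r\,\mathrm dr/r$ is bounded and has compact support. We may therefore integrate~\eqref{eq:one_scale} by Tonelli's theorem and subtract the two sides. This proves~\eqref{eq:mono} with $\Psi^0$ in place of $\Psi$.

\subsection*{Step 3. The integral of $\Psi^0$ is positive}
We integrate by parts in the radial variable and use~\eqref{eq:same_mass}. Since $B$ is supported in $\{|u|\leq\sqrt d\}$, we obtain
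$$\int\Psi^0=\int(A-B)(u)\log\frac{|u|}{\sqrt d}\id u\geq\int A(u)\log\frac{|u|}{\sqrt d}\id u.$$
By~\eqref{eq:phi}, the last integral divided by $|\mathbb S^{d-1}|$ is at least
$$\int_{\sqrt d}^\infty\log\Big(\frac r{\sqrt d}\Big)\frac{\mathrm dr}{r^{1+\sigma}}-\sqrt d\int_0^{\sqrt d}\log\Big(\frac{\sqrt d}r\Big)\frac{\mathrm dr}{r^\sigma}=d^{-\sigma/2}\left(\frac1{\sigma^2}-\frac d{(1-\sigma)^2}\right).$$
This is positive under our assumption~\eqref{eq:sigma}. The function $\Psi=\Psi^0/\int\Psi^0$ then satisfies~\eqref{eq:Psi} and~\eqref{eq:mono}.

\subsection*{Step 4. The limit $\ell'\to\infty$}
By~\eqref{eq:Bragg}, the rescaled measures $E\mapsto(\ell')^{-d}\gd(\ell'E)$ converge vaguely to $\eps\sum_{k\in K}(I(0)-I(k))$ times the Lebesgue measure. By~\eqref{eq:gamma_bound} and the definition of $\gd$, they give a mass at most $Cr^d$ to the ball $\{|u|\leq r\}$, for every $r>0$. A dyadic decomposition and~\eqref{eq:Psi} show that the regions near $0$ and near infinity contribute uniformly little to the integral of $\Psi$. Hence $\int\Psi_{\ell'}\id\gd$ converges to the left side of~\eqref{eq:infinity}.
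\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Using the $\Gamma_n$ as trial states for the potential $w_0$, we find
$$\frac12\int JP\id\gamma\leq f-f_0.$$
By~\eqref{eq:Psi} we have $\Psi_\ell(u)\leq C\ell^\sigma|u|^{-d-\sigma}$. The inequality~\eqref{eq:infinity} therefore gives
$$\eps\sum_{k\in K}\big(I(0)-I(k)\big)\leq C\ell^\sigma(f-f_0)+C\ell^{-\theta}\qquad\text{for }\ell\geq\ell_0.$$
If $f=f_0$ we let $\ell\to\infty$. Otherwise we take $\ell=\max\big(\ell_0,(f-f_0)^{-1/(\theta+\sigma)}\big)$. Since $f-f_0\leq C$, this proves~\eqref{eq:main}.
\end{proof}

\section{Proof of Theorem~\ref{theo:fcc} and of the breaking of symmetry}\label{sec:crystal}

\subsection{Penetrable spheres}

\begin{proof}[Proof of Theorem~\ref{theo:fcc}]
The potential~\eqref{eq:w_fcc} has the form~\eqref{eq:w} with $\sigma=1/3$, with $K=\sqrt2\pi\{\pm1\}^3$ and with $\eps/8$ in place of $\eps$. The set $K$ generates $\Lambda_{\rm fcc}^*$. The superstability of $w_0=\one(|x|<1)$ is seen by dividing the unit cubes into cubes of diameter less than $1$. For $g\geq1$, Theorem~\ref{theo:main} applies with $\tau=1$, $\theta=1/15$ and $\theta/(\theta+\sigma)=1/6$. It remains to estimate $f-f_0$. Define
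$$e_*=\min_{m\in\mathbb N}\left(\hbar^6\binom m2-\mu\hbar^3m\right).$$
The minimum is attained at $m_*=\lceil\mu\hbar^{-3}\rceil$. We have $\mu\leq\hbar^3m_*\leq\mu+1$ and $-\mu(\mu+1)\leq e_*\leq-\mu^2/2$.

\subsection*{Step 1. Lower bound on $f_0$}
Let $q_L$ be the maximal number of points in $Q_L$ with mutual distances at least $1$. Hales' theorem~\cite{Hales} states that no packing of equal balls in $\R^3$ is denser than the face-centered cubic packing. Hence $q_L\leq(\sqrt2+o(1))L^3$.

Given $n$ points in $Q_L$, we join two of them when their distance is less than $1$. This graph has no independent set with more than $q_L$ elements. By Tur\'an's theorem~\cite{Turan}, such a graph has at least $\sum_{i=1}^{q_L}\binom{m_i}2$ edges, where the integers $m_i\geq0$ have sum $n$ and are as equal as possible. Therefore
$$\hbar^6\sum_{i<j}w_0(x_i-x_j)-\mu\hbar^3n\geq q_Le_*.$$
With~\eqref{eq:free_lower} we conclude that $f_0\geq\sqrt2\,e_*-C/g$.

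\subsection*{Step 2. Upper bound on $f$}
Let $0<\delta<1/2$. Consider the cubes $(1+2\delta)y+Q_\delta$, with $y\in\Lambda_{\rm fcc}$, which are contained in $Q_L$. Our trial state is the Slater determinant built from the $m_*$ lowest Dirichlet eigenfunctions of each cube. It has zero entropy and exactly $m_*$ particles in each cube. Two particles in different cubes are at a distance at least $1+2\delta-\sqrt3\delta>1$. The terms involving $w_0$ and $\mu$ thus give $e_*$ per cube. The kinetic energy gives at most $Cg^{-1}\hbar^5m_*^{5/3}\delta^{-2}\leq Cg^{-1}\delta^{-2}$ per cube.

For two particles in the cubes indexed by $y'$ and $y'+y$, the difference of the positions is within $C\delta(1+|y|)$ of the point $y$. Since $P$ vanishes to second order on $\Lambda_{\rm fcc}$, the energy of the tail per cube is at most
$$C\sum_{y\in\Lambda_{\rm fcc}}\frac{\min\big(1,\delta^2(1+|y|)^2\big)}{(1+|y|)^{10/3}}\leq C\delta^{1/3}.$$
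There are $\sqrt2(1+2\delta)^{-3}$ cubes per unit volume. The choice $\delta=g^{-3/7}$ gives $f\leq\sqrt2\,e_*+Cg^{-1/7}$.

\subsection*{Step 3. Conclusion}
We have proved that $f-f_0\leq Cg^{-1/7}$. By Theorem~\ref{theo:main}, $I(0)-I(k)\leq Cg^{-1/42}$ for $k\in K$. By~\eqref{eq:Bragg},
$$I(0)-I(k)=\lim_{\ell\to\infty}\frac1{2\ell^d}\int\varphi(u/\ell)\,|1-e^{ik\cdot u}|^2\id\gamma(u),$$
so Minkowski's inequality shows that $k\mapsto\sqrt{I(0)-I(k)}$ is subadditive. Every $k\in\Lambda_{\rm fcc}^*$ is a sum of at most $C|k|$ elements of $K$, whence $I(0)-I(k)\leq C|k|^2g^{-1/42}$. Finally, $w\geq0$ and~\eqref{eq:free_lower} imply
$$\mu\overline\rho\geq-f-\frac Cg\geq\frac{\mu^2}{\sqrt2}-Cg^{-1/7}.$$
For $g$ large we get $I(0)\geq\overline\rho^2\geq\mu^2/4$, and~\eqref{eq:fcc} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ground}]
Call $e_\Lambda<0$ the classical energy in the statement. By~\eqref{eq:free_lower} we have $f_0\geq e_\Lambda-C/g$. As a trial state we put one particle in the Dirichlet ground state of each cube $y+Q_\delta$, with $y\in\Lambda$. Then $P\leq C\delta^2$ for all the pairs. The continuity and the decay of $w_0$ give $f\leq e_\Lambda+o_{\delta\to0}(1)+Cg^{-1}\delta^{-2}$. Hence $f-f_0\to0$ when $g\to\infty$, uniformly in $T\leq T_0$. By~\eqref{eq:w0} we also have $(C_0+|\mu|)\overline\rho\geq-f-C/g$, so that $I(0)\geq\overline\rho^2$ stays away from zero. We conclude with Theorem~\ref{theo:main}.
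\end{proof}

\subsection{Response to a periodic potential}

Fix $k\in\R^d$ and $h>0$, and define
$$f(h)=\limsup_{L\to\infty}L^{-d}\inf_{\Gamma\text{ in }Q_L}\Big(\cE(\Gamma)-h\int\cos(k\cdot x)\rho_\Gamma\Big),\qquad m_h=\frac{f-f(h)}h.$$

\begin{lem}\label{lem:response}
We have $m_h\geq0$. Every equilibrium state satisfies, for $\ell\geq\ell_0$,\begin{equation}\label{eq:response}
\ell^{-d}\int\varphi(u/\ell)\cos(k\cdot u)\id\gamma(u)\leq m_h^2+C\ell^{-\sigma/2}.
\end{equation}
Here $C$ and $\ell_0$ may also depend on $k$ and $h$, but not on $\hbar$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a state in a translate of $Q_\ell$ and put $Y(\Gamma)=\ell^{-d}|\int e^{-ik\cdot x}\rho_\Gamma|$. We use the construction of Section~\ref{sec:repetition} with $R=1$. If $k\neq0$, we shift each copy by at most $\pi/|k|$ so that its energy in the external potential equals $-h\ell^dY(\Gamma)$. For $k=0$ no shift is needed. As in~\eqref{eq:rough},
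$$(\ell+b)^df(h)\leq\cE(\Gamma)-h\ell^dY(\Gamma)+C\ell^{-\sigma/2}\cD(\Gamma).$$
Taking an almost minimizer and letting $\ell\to\infty$, we find $m_h\geq0$. Next we define
$$X(\Gamma)=\ell^{-d}\cE(\Gamma)-f+C_1\ell^{-\sigma/2}\big(1+\ell^{-d}\cD(\Gamma)\big).$$
For $C_1$ large enough, the previous inequality, \eqref{eq:rough} and~\eqref{eq:apriori} give
$$Y\leq m_h+X/h,\qquad X\geq0,\qquad Y^2\leq C(1+X).$$
Considering separately the cases $X\leq1$ and $X>1$, we deduce that $Y^2\leq m_h^2+CX$.

We now condition $\Gamma$ with the two functions $\ell^{1/2-d}\cos(k\cdot x)$ and $\ell^{1/2-d}\sin(k\cdot x)$. By Lemma~\ref{lem:cond}, this raises the average of $\ell^{-d}\cE$ by at most $C\ell^{-1}\log\ell\,(1+\ell^{-d}\cD(\Gamma))$ and leaves that of $\cD$ unchanged. In each $\Gamma_\alpha$, the variance of $\ell^{-d}\int e^{-ik\cdot x}\id\nu$ is at most $C/\ell$. Applying our bound on $Y^2$ to the $\Gamma_\alpha$ and increasing $C_1$, we obtain
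$$\ell^{-2d}\iint\cos\big(k\cdot(x-y)\big)\rho_\Gamma^{(2)}\leq\Big\langle\Big|\ell^{-d}\int e^{-ik\cdot x}\id\nu\Big|^2\Big\rangle_\Gamma\leq m_h^2+CX(\Gamma).$$
We apply this to the localizations of $\Gamma_n$ given by Lemma~\ref{lem:loc}, and average over $y\in Q_{L_n+2\sqrt d\,\ell}$. By~\eqref{eq:loc_densities} and~\eqref{eq:loc}, the average of $X$ is at most $C\ell^{-\sigma/2}$ in the limit $n\to\infty$. By~\eqref{eq:loc_densities} and~\eqref{eq:Young}, the average of the left side equals that of~\eqref{eq:response} up to $O(1/\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Letting $\ell\to\infty$ in~\eqref{eq:response} gives $m_h\geq\sqrt{I(k)}$ for every $h>0$. Moreover $\cE(\Gamma_{L,h})\geq L^d(f-o(1))$, so the definition of $f(h)$ implies that $L^{-d}\int\cos(k\cdot x)\rho_{\Gamma_{L,h}}\geq m_h-o(1)$ when $L\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{theo:TF}: the semi-classical limit}\label{sec:TF}

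In this section $w_0$ is continuous, so that $w$ is continuous and $\|w\|_*<\infty$. For any continuous $\psi$ with $\|\psi\|_*<\infty$, dominated convergence shows that
$$\omega_\psi(s)=\Big\|\sup_{|v|\leq s}|\psi(\cdot+v)-\psi|\Big\|_*\underset{s\to0}{\longrightarrow}0.$$

We use two standard coherent state estimates. Let $\zeta\in C_c^\infty(\R^d)$ be real, even, normalized in $L^2$ and supported in the unit ball. Put $\vartheta_\hbar=\hbar^{-d/2}\zeta(\cdot/\sqrt\hbar)^2$. First, every state in a cube satisfies
\begin{equation}\label{eq:BL_lower}
\Efree(\Gamma)\geq\int F_T(\rho_\Gamma*\vartheta_\hbar)-C\hbar N(\Gamma).
\end{equation}
Indeed, the entropy of $\Gamma$ is at most that of the quasi-free state with the same $\Gamma^{(1)}$, and the latter is at most that of the Husimi function by Jensen's inequality. See~\cite[Section~3]{LMT}.

Second, let $\rho\geq0$ be an integrable function supported in $Q_L$ with $\int F_T(\rho)<\infty$. Let $m(x,p)$ be the minimizer for $F_T(\rho(x))$, and let $\Gamma$ be the quasi-free state whose one-particle density matrix is the coherent state quantization of $m$. It is a state in $Q_{L+2}$, and the Berezin-Lieb inequality~\cite{Simon} gives
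\begin{equation}\label{eq:BL_upper}
\rho_\Gamma=\rho*\vartheta_\hbar,\qquad \Efree(\Gamma)\leq\int F_T(\rho)+C\hbar\int\rho.
\end{equation}
We also recall that $-C\leq F_T(r)\leq Cr^{1+2/d}$.

\subsection{Convergence of the free energy and of the autocorrelation}

We begin with the upper bound. Averaging~\eqref{eq:w0} over a Poisson process of intensity $\lambda\rho$ and letting $\lambda\to\infty$, we get
$$\frac12\iint w\,\rho\otimes\rho\geq c_0\sum_{z\in\Z^d}\Big(\int_{z+Q_1}\rho\Big)^2.$$
For an almost minimizer $\rho$ of $\ETF$ in $Q_L$, the last sum is thus at most $CL^d$. Let $\Gamma$ be the state in~\eqref{eq:BL_upper}. Its exchange energy is bounded by $C\hbar^{2d}\tr(\Gamma^{(1)})^2\leq C\hbar^d\int\rho$. Hence
$$\cE(\Gamma)\leq\ETF(\rho)+C\big(\hbar+\omega_w(2\sqrt\hbar)\big)L^d,$$
and therefore
\begin{equation}\label{eq:TF_upper}
\limsup_{\hbar\to0}f\leq\liminf_{L\to\infty}L^{-d}\inf\ETF.
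\end{equation}

For the lower bound, let $\Gamma$ be a state in $Q_L$ with $\cE(\Gamma)\leq L^d$, and let $\sqrt\hbar\leq s\leq1$. We take the partition of unity $\eta_j=\eta(\cdot/s-j)$ from the proof of Proposition~\ref{prop:cell}, and we condition $\Gamma$ with the functions $s^{-d-1}\eta_j$ which meet $Q_L$. By Lemma~\ref{lem:cond}, the cost is at most $C_s\hbar^dL^d$. In each $\Gamma_\alpha$, the variables $\int\eta_j\id\nu$ are within $2s^{d+1}$ of their means.

Put $\rho_\alpha=\rho_{\Gamma_\alpha}*\vartheta_\hbar$. As in~\eqref{eq:step3}, we replace a kernel $\psi(x-y)$ by $\sum_{i,j}\psi(si-sj)\eta_i(x)\eta_j(y)$ and bound the covariances. With~\eqref{eq:Young}, this gives
\begin{equation}\label{eq:factorization}
\Big|\Big\langle\iint\psi\id\nu\id\nu\Big\rangle_\Gamma-\sum_\alpha p_\alpha\iint\psi\,\rho_\alpha\otimes\rho_\alpha\Big|\leq C\big(\omega_\psi(Cs)+s^2\|\psi\|_*\big)L^d.
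\end{equation}
We use this with $\psi=w$, for which the diagonal of $\nu\otimes\nu$ contributes $O(\hbar^dL^d)$. Applying~\eqref{eq:BL_lower} to each $\Gamma_\alpha$, we obtain
\begin{equation}\label{eq:TF_lower}
\sum_\alpha p_\alpha\ETF(\rho_\alpha)\leq\cE(\Gamma)+\big(C\omega_w(Cs)+Cs^2+C_s\hbar\big)L^d.
\end{equation}
The $\rho_\alpha$ are supported in $Q_{L+2}$. We take for $\Gamma$ an almost minimizer and let successively $L\to\infty$, $\hbar\to0$ and $s\to0$. Together with~\eqref{eq:TF_upper}, this shows that $\fTF$ exists and that $f\to\fTF$.

Now let $\gamma_n$ be as in the theorem. The bound~\eqref{eq:gamma_bound} is uniform in $\hbar$. Along a subsequence we thus have $\int\psi\id\gamma_n\to\int\psi\id\gamma_{\rm TF}$ for all continuous $\psi$ with $\|\psi\|_*<\infty$, where $\gamma_{\rm TF}$ is some measure. By a diagonal argument there are states at $\hbar_n$, in cubes of side $L_n\to\infty$, which have the free energy $L_n^d(\fTF+o(1))$ and for which~\eqref{eq:gamma} holds with the limit $\gamma_{\rm TF}$. We apply~\eqref{eq:factorization} and~\eqref{eq:TF_lower} to them, with $s=s_n\to0$ slowly enough. This proves that $\gamma_{\rm TF}$ is a Thomas-Fermi autocorrelation.

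\subsection{Convergence of the Bragg intensities}

The diffraction measures $\widehat{\gamma_n}$ are positive and converge to $\widehat{\gamma_{\rm TF}}$ in the sense of distributions, hence vaguely. It follows that
\begin{equation}\label{eq:usc}
\limsup_{n\to\infty}I_n(k)\leq I_{\rm TF}(k)\qquad\text{for all }k\in\R^d.
\end{equation}
The reverse inequality comes from the monotonicity formula. For fixed $\ell$, the function $\Psi_\ell(u)\min(1,|u|^{d+\sigma})P(u)$ is continuous and has a finite norm $\|\cdot\|_*$. The constants in~\eqref{eq:infinity} do not depend on $\hbar$, so we can pass to the limit $n\to\infty$ on its right side. We then let $\ell\to\infty$ as in Step~4 of the proof of Proposition~\ref{prop:mono}. This gives
\begin{equation}\label{eq:deficit}
\limsup_{n\to\infty}\sum_{k\in K}\big(I_n(0)-I_n(k)\big)\leq\sum_{k\in K}\big(I_{\rm TF}(0)-I_{\rm TF}(k)\big).
\end{equation}

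It remains to treat $I_n(0)$. The function $\mu\mapsto f$ is concave, and the negative of the density $\overline\rho_n$ is a supergradient of it. The differentiability of $\fTF$ therefore implies that $\overline\rho_n\to\overline\rho:=-\partial_\mu\fTF$. For $k=0$, the parameter $h$ in Lemma~\ref{lem:response} is a shift of $\mu$. Letting $n\to\infty$, $\ell\to\infty$ and $h\to0$ in~\eqref{eq:response}, in this order, we get $I_{\rm TF}(0)\leq\overline\rho^2$. Since $I_n(0)\geq\overline\rho_n^2$, we have $\liminf I_n(0)\geq I_{\rm TF}(0)$. Inserting this in~\eqref{eq:deficit}, we find
$$\liminf_{n\to\infty}\sum_{k\in K}I_n(k)\geq\sum_{k\in K}I_{\rm TF}(k).$$
With~\eqref{eq:usc} this proves~\eqref{eq:TF}.

Finally, if there were equilibrium states with $I_n(k)=0$ along a sequence $\hbar_n\to0$, then~\eqref{eq:TF} would provide a Thomas-Fermi autocorrelation with no Bragg peak at $k$. This concludes the proof of Theorem~\ref{theo:TF}.\qed

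\subsection{Quasicrystals}

\begin{proof}[Proof of Corollary~\ref{cor:quasi}]
We first check~\eqref{eq:periods}. If $q$ is a Fibonacci number, then $|\phi-p/q|\leq q^{-2}$ for some $p$ coprime to $q$. Any $q$ consecutive multiples of $\phi$ are thus $(2/q)$-dense modulo $1$. Hence every interval of length $s\geq1$ contains an integer $n$ such that $n\phi$ is within $C/s$ of $\Z$. Applying this to each coordinate, we obtain~\eqref{eq:periods} for $K_{\rm ico}$ with $\tau=1$. By scaling it holds for $tK_{\rm ico}$ with the same constants, for all $t\geq1$. The potential $w_0$ is superstable, since it is nonnegative and continuous with $w_0(0)>0$. The constant in Theorem~\ref{theo:main} is therefore independent of $t$, $g$ and $\hbar$, provided that $t\geq1$ and $g\geq t^2$.

Put $\rho_*=\mu/\int w_0$ and $\mu'=\mu+\hbar^3w_0(0)/2$. We apply the inequality $\widehat{w_0}\geq0$ to the difference between $\nu$ and the constant density $\mu'/\int w_0$ on a slightly larger cube, as in~\cite[Section~4.1]{LMT}. For particles in $Q_L$, this gives
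$$\frac12\iint w_0\id\nu\id\nu-\mu'\nu(\R^3)\geq-\frac{(\mu')^2}{2\int w_0}(L+C)^3.$$
By~\eqref{eq:free_lower}, we deduce that $f_0\geq-\mu\rho_*/2-C\hbar^3-C/g$.

For the upper bound, let $\xi_1,\dots,\xi_r$ be a basis of the free abelian group generated by $K_{\rm ico}$. Let $p_m(x)$ be the product of the Fej\'er kernels of order $m$ evaluated at the $\xi_j\cdot x$. This is a nonnegative trigonometric polynomial $\sum_\xi c_\xi e^{i\xi\cdot x}$ with real coefficients. We have $c_0=1$, and $c_k\to1$ for $k\in K_{\rm ico}$ when $m\to\infty$. The trial density $\rho_*p_m(tx)\one_{Q_L}(x)$ gives
$$\fTF\leq\frac{C_m}g-\mu\rho_*+\frac{\rho_*^2}2\sum_\xi c_\xi^2\int w(u)\cos(t\xi\cdot u)\id u.$$
By the Riemann-Lebesgue lemma, the last sum converges when $t\to\infty$ to
$$\int w_0+\eps\Big(\int J\Big)\sum_{k\in K_{\rm ico}}(1-c_k^2).$$
Let $\delta>0$. We choose successively $m$, $t$ and $g\geq t^2$ large, and then $\hbar$ small. By Theorem~\ref{theo:TF}, we obtain $f\leq-\mu\rho_*/2+\delta$ and $f-f_0\leq2\delta$. Since $w\geq0$, we also have $\mu\overline\rho\geq-f-C/g$, so that $I(0)\geq\overline\rho^2\geq\rho_*^2/9$ if $\delta$ is small. For $\delta$ small enough, Theorem~\ref{theo:main} now gives $I(k)\geq I(0)/2$ for all $k\in K$.
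\end{proof}

\begin{thebibliography}{99}

\bibitem{AM}
{\sc M.~Aizenman and P.~A. Martin}, {\em Structure of Gibbs states of one dimensional Coulomb systems}, Comm. Math. Phys., 78 (1980), pp.~99--116.

\bibitem{BCHMR}
{\sc R.~Bauerschmidt, D.~Conache, M.~Heydenreich, F.~Merkl, and S.~W.~W. Rolles}, {\em Dislocation lines in three-dimensional solids at low temperature}, Ann. Henri Poincar\'e, 20 (2019), pp.~3019--3057.

\bibitem{BL}
{\sc X.~Blanc and M.~Lewin}, {\em The crystallization conjecture: a review}, EMS Surv. Math. Sci., 2 (2015), pp.~255--306.

\bibitem{BraLie}
{\sc H.~J. Brascamp and E.~H. Lieb}, {\em Some inequalities for Gaussian measures and the long-range order of the one-dimensional plasma}, in Functional Integration and its Applications, Clarendon Press, Oxford, 1975, pp.~1--14.

\bibitem{Dyson}
{\sc F.~J. Dyson}, {\em Existence of a phase-transition in a one-dimensional Ising ferromagnet}, Comm. Math. Phys., 12 (1969), pp.~91--107.

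\bibitem{EM}
{\sc A.~C.~D. van Enter and J.~Mi\k{e}kisz}, {\em Breaking of periodicity at positive temperatures}, Comm. Math. Phys., 134 (1990), pp.~647--651.

\bibitem{FLS}
{\sc S.~Fournais, M.~Lewin, and J.~P. Solovej}, {\em The semi-classical limit of large fermionic systems}, Calc. Var. Partial Differ. Equ., 57 (2018), Art.~105.

\bibitem{FILS}
{\sc J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon}, {\em Phase transitions and reflection positivity. I. General theory and long range lattice models}, Comm. Math. Phys., 62 (1978), pp.~1--34.

\bibitem{FP}
{\sc J.~Fr\"ohlich and C.~Pfister}, {\em On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems}, Comm. Math. Phys., 81 (1981), pp.~277--298.

\bibitem{Gates}
{\sc D.~J. Gates}, {\em Rigorous results in the mean-field theory of freezing}, Ann. Physics, 71 (1972), pp.~395--420.

\bibitem{GP}
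{\sc D.~J. Gates and O.~Penrose}, {\em The van der Waals limit for classical systems. I. A variational principle}, Comm. Math. Phys., 15 (1969), pp.~255--276.

\bibitem{GT}
{\sc A.~Giuliani and F.~Theil}, {\em Long range order in atomistic models for solids}, J. Eur. Math. Soc., 24 (2022), pp.~3505--3555.

\bibitem{Griffiths}
{\sc R.~B. Griffiths}, {\em Spontaneous magnetization in idealized ferromagnets}, Phys. Rev., 152 (1966), pp.~240--246.

\bibitem{HLS}
{\sc C.~Hainzl, M.~Lewin, and J.~P. Solovej}, {\em The thermodynamic limit of quantum Coulomb systems. Part II. Applications}, Adv. Math., 221 (2009), pp.~488--546.

\bibitem{Hales}
{\sc T.~C. Hales}, {\em A proof of the Kepler conjecture}, Ann. of Math. (2), 162 (2005), pp.~1065--1185.

\bibitem{HR}
{\sc R.~C. Heitmann and C.~Radin}, {\em The ground state for sticky disks}, J. Stat. Phys., 22 (1980), pp.~281--287.

\bibitem{HT}
{\sc P.~Hertel and W.~Thirring}, {\em Free energy of gravitating fermions}, Comm. Math. Phys., 24 (1971), pp.~22--36.

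\bibitem{HMR}
{\sc M.~Heydenreich, F.~Merkl, and S.~W.~W. Rolles}, {\em Spontaneous breaking of rotational symmetry in the presence of defects}, Electron. J. Probab., 19 (2014), no.~111.

\bibitem{Hof}
{\sc A.~Hof}, {\em On diffraction by aperiodic structures}, Comm. Math. Phys., 169 (1995), pp.~25--43.

\bibitem{Israel}
{\sc R.~B. Israel}, {\em Existence of phase transitions for long-range interactions}, Comm. Math. Phys., 43 (1975), pp.~59--68.

\bibitem{JJ}
{\sc S.~Jansen and P.~Jung}, {\em Wigner crystallization in the quantum 1D jellium at all densities}, Comm. Math. Phys., 331 (2014), pp.~1133--1154.

\bibitem{Johansson}
{\sc K.~Johansson}, {\em On separation of phases in one-dimensional gases}, Comm. Math. Phys., 169 (1995), pp.~521--561.

\bibitem{KM}
{\sc J.~G. Kirkwood and E.~Monroe}, {\em Statistical mechanics of fusion}, J. Chem. Phys., 9 (1941), pp.~514--526.

\bibitem{KT}
{\sc T.~Koma and H.~Tasaki}, {\em Symmetry breaking in Heisenberg antiferromagnets}, Comm. Math. Phys., 158 (1993), pp.~191--214.

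\bibitem{Kunz}
{\sc H.~Kunz}, {\em The one-dimensional classical electron gas}, Ann. Physics, 85 (1974), pp.~303--335.

\bibitem{KP}
{\sc H.~Kunz and C.-E. Pfister}, {\em First order phase transition in the plane rotator ferromagnetic model in two dimensions}, Comm. Math. Phys., 46 (1976), pp.~245--251.

\bibitem{LMP}
{\sc J.~L. Lebowitz, A.~Mazel, and E.~Presutti}, {\em Liquid-vapor phase transitions for systems with finite-range interactions}, J. Stat. Phys., 94 (1999), pp.~955--1025.

\bibitem{Lewin}
{\sc M.~Lewin}, {\em Geometric methods for nonlinear many-body quantum systems}, J. Funct. Anal., 260 (2011), pp.~3535--3595.

\bibitem{LMT}
{\sc M.~Lewin, P.~S. Madsen, and A.~Triay}, {\em Semi-classical limit of large fermionic systems at positive temperature}, J. Math. Phys., 60 (2019), p.~091901. arXiv:1902.00310.

\bibitem{Lieb}
{\sc E.~H. Lieb}, {\em Quantum-mechanical extension of the Lebowitz-Penrose theorem on the van der Waals theory}, J. Math. Phys., 7 (1966), pp.~1016--1024.

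\bibitem{LWL}
{\sc C.~N. Likos, M.~Watzlawek, and H.~L\"owen}, {\em Freezing and clustering transitions for penetrable spheres}, Phys. Rev. E, 58 (1998), pp.~3135--3144.

\bibitem{Mermin}
{\sc N.~D. Mermin}, {\em Crystalline order in two dimensions}, Phys. Rev., 176 (1968), pp.~250--254.

\bibitem{OpenAI}
{\sc OpenAI}, {\em A radial continuum phase transition with algebraic decay}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Richthammer}
{\sc T.~Richthammer}, {\em Translation-invariance of two-dimensional Gibbsian point processes}, Comm. Math. Phys., 274 (2007), pp.~81--122.

\bibitem{Ruelle}
{\sc D.~Ruelle}, {\em Statistical Mechanics: Rigorous Results}, W.~A. Benjamin, New York, 1969.

\bibitem{Simon}
{\sc B.~Simon}, {\em The classical limit of quantum partition functions}, Comm. Math. Phys., 71 (1980), pp.~247--276.

\bibitem{Suto}
{\sc A.~S\"ut\H{o}}, {\em Crystalline ground states for classical particles}, Phys. Rev. Lett., 95 (2005), p.~265501.

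\bibitem{Theil}
{\sc F.~Theil}, {\em A proof of crystallization in two dimensions}, Comm. Math. Phys., 262 (2006), pp.~209--236.

\bibitem{Turan}
{\sc P.~Tur\'an}, {\em On an extremal problem in graph theory} (in Hungarian), Mat. Fiz. Lapok, 48 (1941), pp.~436--452.

\end{thebibliography}

\end{document}
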